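\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\hh}{\mathfrak h}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defini}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Fermat metrics and positive Ricci curvature]{Fermat metrics and
positive Ricci curvature\\ on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A change of spacelike section in a stationary spacetime preserves the light
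rays, and alters the Ricci curvature of the Fermat metric through a
Schwarzian term. We construct Finsler collars in which this term dominates.
As a consequence:

(1) Two convex pieces of positive Ricci curvature, whose boundaries also have
positive Ricci curvature, can be glued by an arbitrary diffeomorphism. They
can also be glued along suitable faces.

(2) Every closed simply connected manifold of dimension at least five admits
a Finsler metric of positive Ricci curvature. So, the obstructions of
Lichnerowicz and Hitchin do not extend to Finsler geometry, and in these
dimensions no other obstruction replaces them.
\end{abstract}

\maketitle

\section{Introduction}

The theorem of Bonnet--Myers is valid for Finsler metrics (see \cite{Aus} or
\cite[Th. 7.7.1]{BCS}). Hence a closed Finsler manifold of positive Ricci
curvature has finite fundamental group. In the Riemannian case there are
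further restrictions, since the scalar curvature is positive too. They
exclude many simply connected manifolds, such as $K3\times K3$ \cite{Lich}
and some exotic spheres \cite{Hit}. It is natural to ask which simply
connected manifolds admit a \emph{Finsler} metric of positive Ricci curvature.
We answer this question in dimension at least five.

\begin{thm}\label{main}
Every closed simply connected smooth manifold of dimension $n\geq5$ admits a
Finsler metric of positive Ricci curvature.
\end{thm}

The metrics are smooth and strongly convex away from the zero section, and
the curvature is the usual, unweighted one. Our construction produces
non-reversible metrics. It leaves open the reversible case, dimension four,
and non-trivial finite fundamental groups.

\subsection{Previous results}
Large families of Riemannian examples have been obtained by surgery and by
gluing, notably by Sha and Yang \cite{SY}, Wraith \cite{Wr}, Perelman
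\cite{Per}, Burdick \cite{Bur} and Reiser \cite{Re}. These constructions need
a standard geometry near the place where one cuts. A weight gives more room:
positive Bakry--\'Emery curvature was obtained on simply connected spin
$5$-manifolds by Reiser and Tripaldi \cite{RT}, and on homotopy spheres by Li
\cite{Li}. For Finsler metrics, positive curvature has been studied mostly in
the presence of symmetries (see the survey \cite{DX}). We have not found in
the literature any general existence theorem for the unweighted Finslerian
Ricci curvature.

\subsection{Changes of section}
A Finsler metric $F$ on $M$ is the Fermat metric of the stationary cone
structure $dx^0=F$ on $\R\times M$. Caponio, Javaloyes and S\'anchez
\cite{CJS} studied this correspondence for Randers metrics. They observed
that replacing the section $x^0=0$ by a spacelike graph $x^0=f$ replaces $F$
by $F-df$. The light rays do not change, so one is free to look for a better
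representative in the class of $F$. They used this freedom to obtain
completeness (see \cite{Mat} for general Finsler metrics).

We use it to obtain curvature. The Ricci curvature is the sum of two terms
(Prop. \ref{formula}). The first depends only on the light cones. The second
is a Schwarzian derivative of the time $x^0$ along the rays, and it depends on
the section. We will design cones for which an almost lightlike section makes
the second term win.

\subsection{Applications to gluing}
Roughly speaking, a \emph{block} is a compact manifold of positive Ricci
curvature which ends in an expanding warped collar over a boundary of
positive Ricci curvature (Def. \ref{block}). We prove:
\begin{itemize}
\item[(A)] The boundary metric of a block can be replaced by \emph{any} other
metric of positive Ricci curvature (Th. \ref{collar}). No isotopy between
them is required.
\item[(B)] The union of two blocks along a face is a block, provided that the
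face and its two complements are blocks and that the edge has a Riemannian
metric of positive Ricci curvature (Th. \ref{faces}).
\end{itemize}
Item (A) is the Finslerian part of the work. Item (B) combines (A) with
Riemannian ideas: the long thin links of Perelman \cite{Per}, the slowly
varying cones of Colding and Naber \cite{CN}, and gluing along faces as in
Burdick \cite{Bur}. It allows us to attach handles, by induction on the
dimension.

\subsection{Plan of work}
Section \ref{s2} contains the curvature formulas, and blocks are introduced
in Section \ref{s3}. Item (A) is proved in Section \ref{s4}. In Section
\ref{s5} we prove (B) and deduce Th. \ref{main}. The Riemannian blocks which
start the induction are constructed in the Appendix.

\section{Finsler metrics}\label{s2}

\subsection{Ricci curvature and sections}
Let $F$ be a Finsler metric on an $n$-manifold $M$, with dual norm $F^*$. We
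identify $F$ with $\Sigma=\{F^*=1\}\subset T^*M$. Every smooth hypersurface
whose fibres are compact, strongly convex and surround the origin arises in
this way. The Ricci curvature $\Ric_F$ will be evaluated on unit vectors.

For a curve $B$ of positive definite $j\times j$ matrices, put
\[
\cS[B]=\tfrac12(\log\det B)''-\tfrac14\tr\big((B^{-1}B')^2\big).
\]
In the scalar case $\cS[y^{-2}]=-y''/y$; in particular,
$\cS[e^{\pm t}]=-1/4$. If $\theta'>0$, differentiation gives
\begin{align}
\cS[\theta'\cdot B\circ\theta]&=\theta'^2\,\cS[B]\circ\theta+j\,\cS[\theta'],
\label{chain1}\\
\cS[B\circ\theta]&=\theta'^2\,\cS[B]\circ\theta
+\tfrac12\theta''\,(\log\det B)'\circ\theta. \label{chain2}
\end{align}

Write $\Sigma$ locally as a regular level $\cH=0$, with $\cH<0$ inside. Each
point of $\Sigma$ lies on the graph of $dS$ for some local solution of
$\cH(dS)=0$. Denoting fibre derivatives by $\partial$, put
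\[
Y=\partial\cH(dS),\qquad \tau=dS(Y)>0,\qquad B^{ij}=\partial^2\cH(du^i,du^j),
\]
where $u^1,\dots,u^{n-1}$ are independent first integrals of $Y$. The
following is a form of the well-known relation between curvature and
Schwarzian derivatives (compare with \cite{APD}).

\begin{prop}\label{formula}
With derivatives taken along $Y$,
\[
\cR:=\tau^2\Ric_F(Y/\tau)=\cS[B]-(n-1)\,\cS[\tau].
\]
\end{prop}

\begin{proof}
The field $U=Y/\tau$ is the gradient of the distance function $S$, and so it
is geodesic. Thus $\Ric_F(U)$ is the Ricci curvature, in the direction $U$, of
the osculating Riemannian metric $g_U$ \cite[Sect. 6.2]{Shen}. We have
$g_U=dS^2+g_{ij}du^idu^j$ with $(g_{ij})^{-1}=B/\tau$, because
$\partial^2F^*$ and $\partial^2\cH/\tau$ agree on the tangent spaces to the
fibres of $\Sigma$. By the Riccati equation, $\Ric_F(U)=\cS[B/\tau]$, with
derivatives taken with respect to $S$. Apply \eqref{chain1} to $\theta=S$.
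\end{proof}

The change of section $F\mapsto F-df$ translates $\Sigma$ by $-df$. It
preserves $Y$ and $B$, and replaces $\tau$ by $\tau-df(Y)$. The value of
$\cR$ depends on the choice of $\cH$, but its sign does not.

\subsection{Metrics on a cylinder}
Let $N$ be a closed manifold of dimension $n-1\geq2$, and write the covectors
of $I\times N$ as $p\,dt+\mu$. A \emph{profile} is a smooth family
$\Gamma_t$, $t\in I$, of strongly convex closed curves in the $(p,h)$-plane
which surround the origin and are symmetric under $h\mapsto-h$. Given Finsler
metrics $F_t$ on $N$, we denote by $(\Gamma,F_t)$ the metric
\[
\Sigma=\{(p,F_t^*(\mu))\in\Gamma_t\}.
\]
It is smooth and strongly convex except, possibly, at the two \emph{tips}
$\mu=0$. For a constant $\eta>0$,
\begin{equation}\label{homothety}
(\Gamma_{\eta t},F)\ \text{ is homothetic to }\ (\Gamma_t,\eta F).
\end{equation}

We take $\cH=\Phi(t,p,F_t^*(\mu))$, where $\Phi=0$ defines $\Gamma$, and put
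$v=\Phi_h$. The value of $\cR$ for a fixed Euclidean metric on the slices is
denoted by $\cR_0$. It is a continuous function on $\Gamma$. A \emph{leg} is
a part of $\Gamma$ where we use $\Phi=\pm p+k(t,h)$. Near the tips,
\[
k=-\tau_\pm(t)+\tfrac12\kappa_\pm(t)h^2+O(h^4),\qquad\text{and we put}\quad
\rho_\pm=\sqrt{\tau_\pm/\kappa_\pm}.
\]

\begin{prop}\label{warped}
If $F_t=F$ is constant then, for $\mu\neq0$,
\begin{equation}\label{sum}
\cR=\cR_0+v^2\Ric_F,
\end{equation}
where $\Ric_F$ is evaluated on the unit vector dual to $\mu$. On a leg,
$v=k_h$, $\tau=hk_h-k$ and, with derivatives in $t$ at fixed $h$,
\begin{equation}\label{leg}
\cR_0=\cS[k_{hh}]+(n-2)\,\cS[k_h]-(n-1)\,\cS[\tau].
\end{equation}
At the tips, $\cR_0$ equals
$\cR_\pm=(n-1)(\cS[\kappa_\pm]-\cS[\tau_\pm])$.
\end{prop}

\begin{proof}
By continuity we may assume $\Phi_p\neq0$. Take $S=S_0(t)+h\,\theta(x)$, with
$h$ constant and $\theta$ a local distance function of $F$. Then
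$Y=\Phi_p\partial_t+v\nabla\theta$. As first integrals take $n-2$ first
integrals of $\nabla\theta$, and one of the form $\theta-\Theta(t)$. The
matrix $B$ splits in two blocks. One is a scalar independent of $F$, equal to
$k_{hh}$ on a leg. The other is $(v/h)G$, where $G$ is the matrix associated
to $\theta$ on $(N,F)$. As $\theta'=v$, \eqref{chain1} gives
$\cS[vG]=v^2\Ric_F+(n-2)\cS[v]$.
\end{proof}

A factor $a(t)$ in $F_t=a(t)F$ can be absorbed by the profile. In particular,
the warped product $dt^2+f(t)^2F^2$, whose profile is $p^2+h^2/f^2=1$, obeys
the Riemannian formula. So, it has $\cR>0$ and $\cR_\pm>0$ whenever
\begin{equation}\label{wcond}
f''<0,\qquad \Ric_F>(n-2)f'^2.
\end{equation}

\subsection{Regularization of the tips}
A \emph{smoothing} of $F$ is a smooth function $\hh$ on $T^*N$, with positive
definite fibre Hessian, which is a quadratic form near the zero section and
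equals $F^{*2}$ outside a compact set. To obtain one, interpolate between a
positive quadratic form and $F^{*2}$ by a cut-off which varies slowly in
$\log|\mu|$. We can take $\hh=F^{*2}$ over any compact set near which $F$ is
Riemannian. Put $\hh^\delta(\mu)=\delta^2\hh(\mu/\delta)$.

\begin{lemma}\label{regular}
Let $I$ be compact, and let $\hh_t$ be a smooth family of smoothings of
$F_t$, equal to $F_t^{*2}$ outside a fixed compact set. Assume that
$(\Gamma,F_t)$ has $\cR>0$ for $\mu\ne0$ and that, with derivatives in $t$ at
fixed $(x,\mu)$,
\begin{equation}\label{tip}
\cS[\kappa_\pm\,\partial^2\hh_t]-(n-1)\,\cS[\tau_\pm]>0 .
\end{equation}
Then, for all small $\delta$, replacing $F_t^{*2}$ by $\hh_t^\delta$ in the
equation of $\Sigma$ gives a smooth Finsler metric with $\Ric>0$. If $F_t$
and $\hh_t$ are constant, \eqref{tip} reduces to $\cR_\pm>0$.
\end{lemma}

\begin{proof}
Only a region $|\mu|\leq C\delta$ is modified, and there $k$ is a smooth
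function of $(t,h^2)$. In the variable $\mu/\delta$ we have, together with
derivatives,
\[
Y=\pm\partial_t+O(\delta),\qquad\tau=\tau_\pm+O(\delta^2),\qquad
B=\tfrac12\kappa_\pm\partial^2\hh_t+O(\delta^2).
\]
Moreover, $\mu/\delta$ moves with speed $O(\delta)$. So, the new hypersurface
is strongly convex, and in that region $\cR$ converges uniformly to the
left-hand side of \eqref{tip}.
\end{proof}

The argument is local in $N$. We will work with unregularized metrics and
apply this lemma at the end of each construction, with a single $\delta$.

\section{Blocks}\label{s3}

\begin{defini}\label{block}
Let $W$ be a compact connected manifold of dimension $n\geq3$ with connected
boundary $N$. Let $F$ be a Finsler metric on $N$ with a smoothing $\hh$. We
say that $W$ is a \emph{block over $(F,\hh)$} if there is a positive function
$f$ on a compact interval $I$, satisfying $f'>0$ and \eqref{wcond}, with the
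following property. For all small $\delta>0$, $W$ has a Finsler metric with
$\Ric>0$ which is given by $p^2+\hh^\delta/f^2=1$ on a collar $I\times N$.
Here $t$ increases towards $\partial W$.
\end{defini}

\begin{rem}\label{prolong}
A homothety of ratio $A$ changes $f$ into $Af(\cdot/A)$ and $\delta$ into
$A\delta$. Thus, after a homothety, the collar can be prolonged by any
positive function $f_1$ with $f_1''<0$ and $|f_1'|<\min f'$. Indeed, the two
graphs meet at a concave corner, and smoothing it preserves \eqref{wcond}.
\end{rem}

We need the gluing lemma of Perelman \cite{Per} in a form which allows weak
convexity. As its explicit construction will be used, we include a proof.

\begin{lemma}\label{glue}
Let $g=dz^2+g_z$ be a continuous Riemannian metric, which is smooth with
$\Ric>0$ on each of the sides $z\leq0$, $z\geq0$. Assume that
$\partial_zg|_{0^-}\geq\partial_zg|_{0^+}$. Then, over any compact part of
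$\{z=0\}$, averaging $g_z$ in $z$ at a small scale gives a smooth metric with
$\Ric>0$, equal to $g$ outside a thin neighbourhood of $z=0$.
\end{lemma}

\begin{proof}
With $b=\frac12\partial_zg_z$, the components of the Ricci tensor are
\[
-\tr\partial_zb+|b|^2,\qquad \operatorname{div}b-d\tr b,\qquad
\Ric(g_z)-\partial_zb+2b^2-b\tr b .
\]
Put $J=b_--b_+\geq0$, and replace $g_z$ by its mean over $[z-\eta,z+\eta]$.
For $|z|<\eta$ and $w=(\eta-z)/2\eta$, the new Ricci tensor is
\[
w\Ric_-+(1-w)\Ric_++\tfrac1{2\eta}(\tr J\,dz^2+J)
-w(1-w)\big(|J|^2dz^2+2J^2-J\tr J\big)+O(\eta).
\]
For small $\eta$ the third term dominates the fourth, so the sum is positive.
For $|z|>\eta$ the new metric is $C^2$-close to $g$, and we return to $g$ by a
cut-off. The result is $C^{1,1}$. As the curvature is linear in the second
derivatives, a further mollification in $z$ preserves $\Ric>0$.
\end{proof}

\begin{rem}\label{gluewarp}
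This operation keeps the form of a warped factor $f(z)^2g_N$. If $f'$ jumps
downwards, the new $f''$ tends to $-\infty$ in the layer $|z|<\eta$, while
the new $f'$ stays between the one-sided slopes, up to a small error. So,
\eqref{wcond} is preserved. Hence the lemma also applies when the metric is
Riemannian on one open part of the hypersurface and, on the rest, is a warped
product with a Finslerian fibre which satisfies \eqref{wcond}.
\end{rem}

\begin{prop}\label{examples}
The following manifolds are blocks:
\begin{itemize}
\item[(a)] $D^i$ and $S^j\times D^i$, for $i\geq3$ and $j\geq2$;
\item[(b)] the linear $D^i$-bundles over $S^2$, for $i\geq3$;
\item[(c)] $\CP^2$ and $S^2\times S^2$, with an open disc removed.
\end{itemize}
\end{prop}

The proof is Riemannian and is postponed to the Appendix.

\section{Changes of section applied to collars}\label{s4}

\begin{thm}\label{collar}
Let $W$ be a block. Then $W$ is a block over $(F_1,\hh_1)$, for every Finsler
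metric $F_1$ on $\partial W$ with $\Ric_{F_1}>0$ and every smoothing $\hh_1$.
\end{thm}

We will enlarge the slices until they are almost flat, change their metric,
and shrink them again. Meanwhile, all the curvature must come from the
profile.

\subsection{Small slices}
When the slices are small, only the tips matter.

\begin{lemma}\label{join}
Let $\Gamma^0,\Gamma^1$ be profiles on compact intervals, both with
$\rho_\pm'>0$ and $\cR_\pm>0$, and let $\Ric_F>0$. There are $A>0$ and a
profile $\Gamma$ with $\cR_\pm>0$ such that, for all small $a>0$, the metric
$(\Gamma,aF)$ has $\cR>0$, begins as $(\Gamma^0,aF)$, and ends with a piece
homothetic to $(\Gamma^1,AaF)$.
\end{lemma}

\begin{proof}
Join $\Gamma^0$ to $\Gamma^1$ by any profile. Stretch the $h$-axis by a factor
which is constant on the two given pieces and increases fast enough in
between. This multiplies $\rho_\pm$ by the same factor, so we get
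$\rho_\pm'>0$ everywhere. Next replace $t$ by $\psi(t)$, with $\psi'>0$. By
\eqref{chain2}, $\cR_\pm$ becomes
\[
\psi'^2\cR_\pm-(n-1)\,\psi''(\log\rho_\pm)'.
\]
This is positive if $\psi$ is concave, affine on the given pieces, and
$\psi''/\psi'^2$ is very negative wherever $\cR_\pm\leq0$. We take $\psi'=1$
on the first piece; the last one is then described by \eqref{homothety}. Now
$\cR_0>0$ near the tips, and $v$ is bounded away from zero elsewhere. So,
\eqref{sum} gives $\cR>0$ for small $a$.
\end{proof}

\subsection{An almost lightlike section}
Our starting point is the singular profile
\begin{equation}\label{model}
|h|=p-e^{-t}p^2,\qquad 0\leq p\leq e^t .
\end{equation}
It is dual to $e^t(\dot t+|\dot x|)^2/4|\dot x|$, a metric of Berwald's square
type. The origin is one of its two corners, so the section is lightlike. The
profile is invariant under translations in $t$ combined with dilations.

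Take $\Phi=h-p+e^{-t}p^2$ for $h>0$, and put $w=e^{-t}p$. Along $Y$,
\[
t'=2w-1,\qquad w'=w(1-w),\qquad v=1,\qquad \tau=hw/(1-w).
\]
Hence $2w-1=\tanh(s/2)$ for a suitable flow parameter $s$, and $\tau$ is
proportional to $e^s$. The scalar block of $B$ is $2e^{-t}/t'^2$, which is
proportional to $\sinh^{-2}(s/2)$. Therefore,
\begin{equation}\label{gain}
\cR_0=-\frac14+\frac{n-1}4=\frac{n-2}4 .
\end{equation}
Here the first summand comes from the cones and the second from the section.

We must round the corners and make the section spacelike. The second step is
delicate. Near the corner at the origin $\tau\sim h^2e^{-t}$, the change of
section adds a multiple of $e^t$, and $-\cS$ of the sum is negative where both
terms are comparable. To avoid this, we first turn $e^{-t}$ into $e^t$ for
very small $h$.

Fix a smooth nondecreasing function $\phi$ with $\phi=0$ for $t\leq0$ and
$\phi=t$ for $t\geq1$. Given $T>3$, we will choose small numbers $h_1>h_2$,
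$\varepsilon$ and $m$. Put
\[
\bar h=\sqrt{h^2+m^2},\qquad z=e^{-t}\bar h,\qquad
\xi(z)=\tfrac12\big(1-\sqrt{1-4z}\big)=z+z^2+\cdots .
\]
Let $\lambda(\bar h)\in[0,1]$ be a cut-off, equal to $0$ for $\bar h\geq h_1$
and to $1$ for $\bar h\leq h_2$, and let
\[
\Omega_+=1,\quad\Omega_-=\big(1-\lambda+\lambda e^{-\phi(t)}\big)^{-2},\qquad
\varepsilon_+=1-\varepsilon,\quad\varepsilon_-=\varepsilon .
\]
The profile $\Gamma$ consists of the \emph{waist} $z\geq1/8$, where
\[
\Phi=\bar h-q+e^{-t}q^2,\qquad q=p+\varepsilon e^t,
\]
and of two legs $z\leq1/8$, where $\Phi=\pm p+k_\pm$ and
\[
k_\pm=e^t\big(z+(\xi(z)-z)\,\Omega_\pm-\varepsilon_\pm\big).
\]
For $h_1<1/8$ these pieces fit smoothly, because $\Omega_-=1$ unless $t>0$ and
$\bar h<h_1$. The term $\varepsilon e^t$ is the change of section by
$f=\varepsilon e^t$.

Finally, fix a nonincreasing cut-off $\chi$, equal to $1$ for $t\leq0$ and to
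$0$ for $t\geq1/2$. A \emph{slowdown} is a change of parameter $\psi$ with
$\psi'(t)=\eta+(1-\eta)\chi(t-t_0)$, for some $0<\eta\leq1$ and some $t_0$.

\begin{lemma}\label{profile}
There is a constant $C$, depending only on $n$, with the following property.
For every $T>3$ one can choose $h_1,h_2,\lambda,\varepsilon$ and $m_0>0$ so
that $\Gamma$ is a profile in the range $t\leq T$, $me^{-t}\leq m_0$, and:
\begin{itemize}
\item[(i)] On the legs, $v\leq C$, and the derivatives of orders $1$ to $4$ of
$\log k_h$, $\log k_{hh}$ and $\log\tau$, with respect to $t$ and $\log h$,
are bounded by $C$. After division by $e^t$, the waist is as close as desired
to a fixed compact part of \eqref{model}.
\item[(ii)] $\cR_0\geq-C$ everywhere.
\item[(iii)] $\cR_0\geq1/5$ if $1\leq t\leq T$, and also wherever $v\leq1/2$.
Moreover, $\rho_\pm'>0$.
\item[(iv)] For every slowdown, the profile $\Gamma_{\psi(t)}$ has
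$\cR_0\geq-C$ everywhere and $\cR_0>0$ where $v\leq1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose the parameters in the following order, each in terms of $T$ and of
the previous ones: $h_1$ small; $\lambda$ slowly varying in $\log\bar h$, which
fixes $h_2$; $\varepsilon$ small; and $m_0$ small. Write $P\approx Q$ if
$\log(P/Q)$ and its derivatives up to order $4$ in $(t,\log h)$ can be made as
small as desired in this way.

The $t$-derivatives of $\log\Omega_-$ are bounded independently of $T$. Those
which involve $\bar h$ are small, and $z\Omega_-\leq h_1e^{2T}$ where
$\Omega_-\neq1$. Differentiating $k_\pm$, and using $me^{-t}\ll\varepsilon$ in
the last formula, we get
\begin{equation}\label{approx}
\begin{gathered}
k_h\approx\xi'(z)\frac h{\bar h},\qquad
k_{hh}\approx e^{-t}\xi''(z)\,\Omega_\pm\frac{h^2}{\bar h^2}
+\xi'(z)\frac{m^2}{\bar h^3},\\
\tau\approx e^t\big((z\xi'(z)-\xi(z))\,\Omega_\pm+\varepsilon_\pm\big).
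\end{gathered}
\end{equation}
All the terms are positive, so $\Gamma$ is a profile. The functions $\xi'$,
$\xi''$ and $z\xi'-\xi$ have bounded logarithmic derivatives in $\log z$ on
$(0,1/8]$. Such bounds pass to products and to sums of positive functions.
This proves (i), and then (ii) follows from \eqref{leg} and the compactness of
the waist.

Let $1\leq t\leq T$. For $\bar h\geq h_1$, the profile converges to
\eqref{model} as $\varepsilon,m_0\to0$. The model has $\cR_0=(n-2)/4$ on the
waist, and this value is multiplied by $k_h^2\geq1$ on the legs. For
$\bar h\leq h_1$ we have $k_h\approx h/\bar h$, and there are three cases.
\begin{itemize}
\item On the leg $+$: $\tau\approx e^t$ and
$k_{hh}\approx2e^{-t}h^2/\bar h^2+m^2/\bar h^3$.
\item On the leg $-$, for $\bar h\geq h_2$: $\tau\approx h^2y^{-2}$ and
$k_{hh}\approx2y^{-2}$, where $y=(1-\lambda)e^{t/2}+\lambda e^{-t/2}$
satisfies $y''=y/4$.
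\item On the leg $-$, for $\bar h\leq h_2$:
$\tau\approx e^t(\bar h^2+\varepsilon)$ and
$k_{hh}\approx2e^th^2/\bar h^2+m^2/\bar h^3$.
\end{itemize}
A sum $\alpha e^{\pm t}+\beta$ with $\alpha,\beta\geq0$ has $\cS\geq-1/4$,
since its logarithm is convex with slope at most $1$ in absolute value. So, up
to small errors, $\cS[k_h]=0$, $\cS[\tau]=-1/4$ and $\cS[k_{hh}]\geq-1/4$ in
all three cases. By \eqref{leg}, $\cR_0\geq(n-2)/4-1/20\geq1/5$.

If $v\leq1/2$, we are on a leg with $\bar h\leq2m$. For any $t$,
\eqref{approx} then gives $k_h\approx h/\bar h$, $k_{hh}\approx m^2/\bar h^3$
and $\tau\approx\varepsilon_\pm e^t$. Thus $\cR_0$ is close to $(n-1)/4$,
$\rho_\pm'>0$, and
\[
\mathcal D:=\partial_t\log\big(k_{hh}\,k_h^{n-2}\,\tau^{1-n}\big)<0 .
\]
This completes (iii). By \eqref{chain2}, a slowdown changes $\cR_0$ on the
legs into $\psi'^2\cR_0+\frac12\psi''\mathcal D$, where $\psi''\leq0$ and
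$\mathcal D$ is bounded. On the waist, $\cR_0$ depends continuously on the
derivatives of $\psi$, which are uniformly bounded. This gives (iv), after
enlarging $C$.
\end{proof}

\subsection{Slowly varying slices}
The profile degenerates as $T$ grows. It is essential that the next estimate
does not.

\begin{lemma}\label{slow}
Let $\Gamma$ be as in Lemma \ref{profile}, and let $\omega>0$ be small.
\begin{itemize}
\item[(a)] Let $F_\vartheta$, $\vartheta\in[0,1]$, be a smooth family of
Finsler metrics on $N$. If the derivatives of $\vartheta(t)$ of orders $1$ to
$4$ are bounded by $\omega$, then $(\Gamma,\omega^{-1}F_{\vartheta(t)})$ has
$\cR=\cR_0+O(\omega)$.
\item[(b)] If the same bounds hold for $\log a(t)$, then $(\Gamma,a(t)F)$ has
$\cR=\cR_0+v^2a^{-2}\Ric_F+O(\omega)$.
\end{itemize}
The implied constants are independent of $T$ and of the parameters of
$\Gamma$.
\end{lemma}

\begin{proof}
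In (b), by \eqref{sum}, it is enough to consider Euclidean $F$. Then, in both
cases, there are local coordinates in $N$ in which the derivatives of the dual
norm $h(t,x,\mu)$ that involve $t$ or $x$ are $O(\omega)$ on unit covectors.
The case $\omega=0$ corresponds to a fixed Minkowski norm, taken from a compact
family, and it gives $\cR=\cR_0$. On the waist, the result follows by
compactness.

Fix a point of a leg, at time $t_0$. Multiply all covectors by a constant so
that $h=1$ at this point. This changes neither $\cR$ nor the bounds in Lemma
\ref{profile} (i). Take $S(t_0,\cdot)$ linear in $x$, and put $\mu=d_xS$.
Covectors which annihilate $Y$ are identified with covectors of $N$ by
restriction. Then
\[
Y=\pm\partial_t+v\,\partial h,\qquad
B=v\Big(\partial^2h+\frac eh\,\partial h\otimes\partial h\Big),\qquad
e=\frac{hk_{hh}}{k_h}\leq C .
\]
By the Hamilton--Jacobi equation, the derivatives of $\mu$ of positive order
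are $O(\omega)$ at the point. Take a basis $\alpha_1,\dots,\alpha_{n-1}$ of
$T^*N$ transported by the flow of $Y$. At the point, let $\alpha_1=\mu$, and
let the other elements annihilate $\partial h$ and be orthonormal for
$\partial^2h$. In this basis, the first two derivatives of $h$, $\partial h$
and $\partial^2h$ along $Y$ are $O(\omega)$. Those of $\log v$, $\log e$ and
$\log\tau$ differ by $O(\omega)$ from their values for $\omega=0$.

The only difficulty is that the value $e_0$ of $e$ at the point may be small,
while $\partial^2h(\mu,\cdot)=0$. However, $\mathcal L_YdS=d\tau$ gives
\[
\mu'=d_x\tau=v\,e\,d_xh .
\]
So, $\mu'$ and $\mu''$ are $O(e_0\omega)$, and the same bound holds for the
$2$-jet of $\partial^2h(\alpha_1,\cdot)=\partial^2h(\alpha_1-\mu,\cdot)$.
Replace $\alpha_1$ by $\alpha_1/\sqrt{e_0}$, which does not change $\cS[B]$.
Now the matrix of $B/v$ is the identity at the point, and its $2$-jet is
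bounded and differs by $O(\omega)$ from the one for $\omega=0$. Prop.
\ref{formula} concludes the proof.
\end{proof}

\subsection{Construction of the collar}

\begin{proof}[Proof of Th. \ref{collar}]
Let $W$ be a block over $(F_0,\hh_0)$. Put
$F_\vartheta^{*2}=(1-\vartheta)F_0^{*2}+\vartheta F_1^{*2}$, and interpolate
the smoothings in the same way. With $C$ as in Lemma \ref{profile}, fix $a_*$
such that
\begin{equation}\label{astar}
a_*^{-2}\Ric_{F_i}\geq4(C+1),\qquad i=0,1 .
\end{equation}
Fix $\omega<1/a_*$ so small that the errors in Lemma \ref{slow} are less than
$1/10$. We take $\omega$ also so small that \eqref{tip} holds for the slices
in that lemma. This is possible independently of $T$, as the left-hand side of
\eqref{tip} is $\cR_\pm+O(\omega)$ by Lemma \ref{profile} (i).

\emph{The central part.} Consider slices $a(t)F_{\vartheta(t)}$ with $a=a_*$
and $\vartheta=0$ on $[0,1]$. Next, and always at the rate allowed by Lemma
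\ref{slow}, let $a$ grow to $1/\omega$, let $\vartheta$ go from $0$ to $1$,
and let $a$ return to $a_*$. Choose $T$ so that this ends before $T-1$. Only
now choose $h_1,h_2,\lambda,\varepsilon$ and $m_0$.

For $1\leq t\leq T$, Lemmas \ref{profile} (iii) and \ref{slow} give $\cR>0$.
For $t\leq1$ we also have $\cR>0$, as long as $me^{-t}\leq m_0$ and the slices
are $a(t)F_0$ with $a\leq a_*$ varying slowly. Indeed, use Lemma \ref{profile}
(iii) where $v\leq1/2$, and Lemma \ref{profile} (ii) with \eqref{astar} where
$v\geq1/2$.

\emph{The inner end.} Let $\Gamma^0$ be the profile $p^2+h^2/t=1$ near $t=1$,
which has $\rho_\pm'>0$ and $\cR_\pm>0$. By Rem. \ref{prolong}, $W$ can be made
to end with $(\Gamma^0,aF_0)$, for any small $a$.

For $t\leq0$ we have $\Omega_\pm=1$, so $e^{-t}\Gamma_t$ depends only on
$me^{-t}$. Define $t_*$ by $me^{-t_*}=m_0$. Up to a homothety and a
translation, the restriction of $\Gamma$ to $[t_*,t_*+1]$ does not depend on
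$m$, provided that $t_*<-1$. By Lemma \ref{join}, we can prolong $W$ so that
it ends with this profile and with slices $a_0F_0$, for some $a_0\leq a_*$
independent of $m$. Now choose $m$ so small that there is time, in
$[t_*+1,0]$, for $a$ to grow slowly from $a_0$ to $a_*$. This connects $W$ to
the central part.

\emph{The outer end.} Apply a slowdown starting at $T-1$, and continue until
$\psi=T$. By Lemma \ref{profile} (iv) and \eqref{astar}, $\cR$ and $\cR_\pm$
remain positive. By \eqref{homothety}, the metric ends with a piece homothetic
to $(\Gamma,\eta a_*F_1)$, where $\Gamma$ is restricted to a fixed interval
near $T$ and $\eta$ is as small as we wish. Lemma \ref{join} connects it to
$(\Gamma^0,aF_1)$, with $a$ small. This is the warped product with
$f=a\sqrt t$, which satisfies \eqref{wcond}.

Finally, apply Lemma \ref{regular} to the whole added collar.
\end{proof}

\begin{cor}\label{closed}
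The union of two blocks along any diffeomorphism of their boundaries admits a
Finsler metric with $\Ric>0$.
\end{cor}

\begin{proof}
By Th. \ref{collar}, both are blocks over the same $(F,\hh)$. After a
homothety, their warping functions meet at a concave corner. Smooth it and
apply Lemma \ref{regular}.
\end{proof}

\section{Collars applied to handle decompositions}\label{s5}

\subsection{Gluing along a face}

\begin{thm}\label{faces}
Let $W_1,W_2$ be blocks of dimension $n\geq4$ with
$\partial W_i=V\cup_XV_i$, where $V,V_1,V_2$ are blocks of dimension $n-1$
with common boundary $X$. Assume that $X$ has a Riemannian metric $g_X$ with
$\Ric>0$. Then $W_1\cup_VW_2$ is a block.
\end{thm}

\begin{proof}
\emph{Step 1: long links.} By Th. \ref{collar} and Rem. \ref{prolong}, the
interiors of $V,V_1,V_2$ have Finsler metrics with $\Ric>0$ and with the
Riemannian end $dr^2+r\,g_X$, $r\geq r_1/2$. We take $r_1$ so large that
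$\Ric_X\geq(n-3)/2r_1$. The \emph{core} of each of them is the complement of
$\{r>r_1\}$. Fix a smoothing on each core which is trivial near its boundary.

Let $\ell=3\pi/4$. Choose a positive function $\beta$ on $(0,\ell)$, symmetric
about $\ell/2$, with $\beta=\sqrt r$ near $0$ and $\beta''<-\frac32\beta$. For
example, smooth the minimum of $\sqrt r$, $\sqrt{\ell-r}$ and a small multiple
of $\cos(1.3(r-\ell/2))$. For small $c>0$, define a metric $g_c$ on
$\partial W_i$ as follows. Take the \emph{neck}
\[
dr^2+c\,\beta(r)^2g_X,\qquad cr_1\leq r\leq\ell-cr_1,
\]
and attach the core of $V$ at the left end and that of $V_i$ at the right end,
both scaled by $c$. On the neck, $c\beta'^2\leq1/4r_1$. So, the Ricci curvature
is $-(n-2)\beta''/\beta$ in the direction of $r$, and at least
$\Ric_X/2c\beta^2$ along $X$. Hence $\Ric>\frac32(n-2)$ on all of
$\partial W_i$, for $c\leq c_0$.

Every metric constructed below is Riemannian except over the cores. There it
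is a warped product satisfying \eqref{wcond}, and it is regularized at the end
with the fixed smoothings.

\emph{Step 2: opening the cone.} By Th. \ref{collar}, $W_1$ and $W_2$ are blocks
over $g_{c_0}$. Let $L_0<1$ be smaller than the slopes of both collars. Choose a
path $(L_s,c_s)$, $s\in[0,1]$, from $(L_0,c_0)$ to $(1.1,c_1)$, such that:
\begin{itemize}
\item $L_s<1.2$, $c_s\leq c_0$, and $c_s$ is constant near $s=0$ and $s=1$;
\item $L_sc_s$ and the volume of the neck of $G_s=L_s^2g_{c_s}$ have negative
derivative.
\end{itemize}
It suffices to let $c_s$ decrease fast while $L_s$ increases, because the neck
of $g_c$ has volume $c^{(n-2)/2}\int_{cr_1}^{\ell-cr_1}\beta^{n-2}dr$ times a
constant. We may assume that $c_1r_1<1/10$.

Identify the manifolds $(\partial W_i,G_s)$ so that $G_s$ varies by homotheties
near the cores. The derivative of the volume density is negative there, and it
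has negative integral over the neck. By Moser's argument, we can modify the
identification inside the neck so that $\tr\partial_sG_s<0$ everywhere on it.
No modification is needed near $s=0,1$.

Following \cite{CN}, consider $dt^2+t^2G_s$ with $s=\epsilon\log t$. Over the
neck, the formulas in Lemma \ref{glue} give, in an orthonormal frame,
\[
t^2\Ric=\begin{pmatrix}
-\frac\epsilon2\tr\partial_sG_s+O(\epsilon^2)&O(\epsilon)\\
O(\epsilon)&\Ric(G_s)-(n-2)+O(\epsilon)\end{pmatrix}.
\]
This is positive for small $\epsilon$, since $\Ric(G_s)>n-2$. Over the cores,
the warping function $tL_sc_s$ satisfies \eqref{wcond}. By Rem. \ref{prolong},
this collar can be attached to $W_i$. It ends as a warped product over
$g_{c_1}$ with slope greater than $1$. By the same remark, for any small
$t_0>0$ we can make $W_i$ end with
\[
g=dt^2+\sin^2t\;g_{c_1},\qquad t_0\leq t\leq\pi/3 .
\]
Over the neck, $g$ is a warped product over a region of the unit $2$-sphere,
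with fibre $b^2g_X$, where $b=\sqrt{c_1}\,\beta(r)\sin t$.

\emph{Step 3: the faces.} Let $\chi_1(r)$ be a nonincreasing cut-off, equal to
$1$ for $r\leq1/10$ and to $0$ for $r\geq1/5$. Solve $u''+u=\chi_1$ with
$u(0)=1$, $u'(0)=0$, and extend $u$ by $1$ to the core of $V$. Then $u'\leq0$,
and $u=A\cos(r-r_2)$ for $r\geq1/5$, with $A>0$ and $r_2\leq1/5$. In
particular, $u$ vanishes at $r_2+\pi/2$, inside the neck. Moreover,
\[
(\beta u+\beta'u')'=\beta'\chi_1+u'(\beta+\beta'')\geq0 .
\]
Thus $\Hess u+u\,g_{c_1}\geq0$, and this form is positive along $X$.

Let $\theta$ be small and $t_0<\theta$. Remove from $W_i$ the region where
$u>0$ and $\Psi:=u\sin t-\tan\theta\cos t>0$. As
\[
\Hess\Psi=-\Psi g+\sin t\,(\Hess u+u\,g_{c_1}),
\]
the resulting face $\Psi=0$ is weakly convex, and strictly so along $X$. Over
the core of $V$ it is the level $t=\theta$. The faces of $W_1$ and $W_2$ have
isometric neighbourhoods. So, we can glue them by Lemma \ref{glue} and Rem.
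\ref{gluewarp}, obtaining $\Ric>0$.

\emph{Step 4: the new boundary.} Near $t=\pi/4$, the face lies over a great
circle of the base. Let $o$ be the point of this circle closest to the pole
$t=0$; their distance is $O(\theta)$. In each half, take a curve in the base
which is the circle of radius $\pi/4$ about $o$ near the face, and the circle
$t=\pi/4$ away from the face. It can be chosen $O(\theta)$-close to $t=\pi/4$
in the $C^\infty$ topology.

The two curves meet the face orthogonally, and join into a smooth curve of the
glued base. Together with the cores of $V_1$ and $V_2$, they determine a closed
hypersurface $N'$, which bounds a copy of $W_1\cup_VW_2$. For small $\theta$,
each half of $N'$ is strictly convex and its induced metric has $\Ric>0$,
because this is true for the level $t=\pi/4$.

Both properties survive the averaging of Step 3, if its scale is small enough.
Indeed, near the crossing point the base metric changes by a $C^\infty$-small
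amount. The gradient of $b$ stays close to a convex combination of its
one-sided values, so its outward component remains positive. This gives strict
convexity. The induced metric is $ds^2+b^2g_X$, where $b_s$ had a downward
jump. As in Rem. \ref{gluewarp}, the inequalities $b_{ss}<0$ and
$\Ric_X>(n-3)b_s^2$ are preserved, and they give $\Ric>0$.

Let $F'$ be the induced metric. Attach $dt^2+f^2F'^2$ along $N'$, with $f(0)=1$,
$f''<0$ and $f'>0$ small. Lemma \ref{glue} and Rem. \ref{gluewarp} apply once
more, and Lemma \ref{regular} finishes the proof.
\end{proof}

\subsection{Attaching handles}
For a closed manifold $N$, denote by $N^\circ$ the complement of an open disc.
Call a closed $4$-manifold \emph{standard} if it is $S^4$ or a connected sum
of $S^2$-bundles over $S^2$.

\begin{lemma}\label{four}
If $N$ is standard, then $N^\circ$ is a block.
\end{lemma}

\begin{proof}
The non-trivial bundle is $\CP^2\#\overline{\CP}{}^2$. Thus $N^\circ$ is $D^4$
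or a boundary connected sum of the blocks in Prop. \ref{examples} (c). Apply
Th. \ref{faces} with $V=V_1=V_2=D^3$.
\end{proof}

\begin{thm}\label{handles}
Let $W$ be a compact simply connected manifold of dimension $n\geq5$, whose
boundary is non-empty, connected and simply connected. If $n=5$, assume that
$\partial W$ is standard. Then $W$ is a block.
\end{thm}

\begin{proof}
We argue by induction on $n$. By Lemma \ref{four} or by the inductive
hypothesis, we know that:
\begin{itemize}
\item[$(*)$] $N^\circ$ is a block for every closed simply connected
$(n-1)$-manifold $N$, assumed standard if $n=5$.
\end{itemize}
Apply handle trading \cite[Th. 8.1]{Mil} from both ends of the cobordism
between $S^{n-1}$ and $\partial W$. It shows that $W$ is obtained from $D^n$ by
attaching handles of indices $2,\dots,n-2$, in increasing order.

\emph{Index $2$.} Circles in $S^{n-1}$ are unknotted and unlinked. So, these
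handles give a boundary connected sum of linear $D^{n-2}$-bundles over $S^2$.
It is a block by Prop. \ref{examples} (b), $(*)$ and Th. \ref{faces} with
$V=D^{n-1}$. Its boundary is simply connected.

\emph{Index $3\leq k\leq n-3$.} Here $n\geq6$. Let $W_1$ be the block already
built, and let $W_2=D^k\times D^{n-k}$ be the handle. Then
$V=S^{k-1}\times D^{n-k}$ and $V_2=D^k\times S^{n-k-1}$ are blocks, and
$X=S^{k-1}\times S^{n-k-1}$ has positive Ricci curvature. The attaching sphere
has codimension at least $3$, so the complement $V_1$ of $V$ in $\partial W_1$
is simply connected. Its boundary $X$ is simply connected, and equals
$S^2\times S^2$ if $n=6$. By the inductive hypothesis, $V_1$ is a block, and
Th. \ref{faces} applies. The new boundary is again simply connected.

\emph{Index $n-2$.} Seen from $\partial W$, these are $2$-handles attached to a
simply connected manifold of dimension at least $4$. So, each of them is
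attached along a circle which bounds a disc. Hence every level in this range
is a connected sum of $\partial W$ and $S^{n-3}$-bundles over $S^2$, and
$(*)$ applies to it.

Let $N'$ be the level just above one of these handles. The elementary cobordism
is the boundary connected sum of $N'\times[0,1]$ and a linear $D^{n-2}$-bundle
$E$ over $S^2$, and the level just below is $N'\#\partial E$. Therefore,
attaching the handle amounts to gluing $W_2=E$ along $V=(\partial E)^\circ$.
The complements are $V_1=(N')^\circ$ and $V_2=D^{n-1}$, and $X=S^{n-2}$. By
$(*)$, Th. \ref{faces} applies again.
\end{proof}

\begin{proof}[Proof of Th. \ref{main}]
The manifolds $M^\circ$ and $D^n$ are blocks, by Th. \ref{handles} and Prop.
\ref{examples}. Apply Cor. \ref{closed}.
\end{proof}

\section{Appendix: the Riemannian blocks}

\begin{proof}[Proof of Prop. \ref{examples}]
It is enough to find a Riemannian metric with $\Ric>0$ whose boundary is weakly
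convex and has $\Ric>0$. Indeed, a small conformal change which fixes the
boundary metric makes the boundary strictly convex. Then Lemma \ref{glue}
attaches a warped collar of small slope. For (a), take round hemispheres and
their products with round spheres.

Next consider $(S^3\times D^i)/S^1$, where $D^i$ is a round hemisphere and
$i\geq2$. The circle acts on $S^3\subset\mathbb C^2$ with weights $(1,1)$ or
$(1,2)$. On $D^i$ it acts by rotating a plane with weight $1$ or, if
$i\geq3$, possibly trivially. The boundary is totally geodesic.

Let $(v_1,v_2)\neq0$ be horizontal. If $v_1\neq0$, there is a horizontal vector
$(w_1,0)$ with $w_1\perp v_1$ and $w_1\neq0$. If $v_1=0$, take any $w_2$
independent of $v_2$ and complete it to a horizontal vector. In both cases we
get a horizontal plane of positive curvature, so O'Neill's formula gives
$\Ric>0$. The same argument works for the boundary $(S^3\times S^{i-1})/S^1$;
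for $i=2$, the case $v_1=0$ does not occur there. The weights $(1,1)$ give the
two bundles in (b) when $i\geq3$, and $(\CP^2)^\circ$ when $i=2$.

The weights $(1,2)$ with $i=2$ give the weighted projective plane
$\mathbb P(1,2,1)$ minus a smooth ball. It has one singular point, of type
$\mathbb C^2/\pm1$. The minimal resolution of $\mathbb P(1,2,1)$ is the second
Hirzebruch surface, which is diffeomorphic to $S^2\times S^2$. We resolve the
point metrically, in the spirit of Anderson \cite{And}.

In normal coordinates, our metric and $e^{-2|x|^2}dx^2$ have the same $1$-jet
at $0$, and both have $\Ric>0$ near $0$. Interpolate between them by a cut-off
which varies slowly in $\log|x|$, as in \cite{GY}. The Ricci tensor of the
result is a convex combination of theirs plus a small error. So, we may assume
that the metric is $e^{-2|x|^2}dx^2$ near $0$.

Now take the Ricci-flat Eguchi--Hanson metric on the resolution,
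\[
g_\epsilon=\frac{dr^2}{1-\epsilon^4r^{-4}}+r^2(\sigma_1^2+\sigma_2^2)
+r^2(1-\epsilon^4r^{-4})\,\sigma_3^2,\qquad r\geq\epsilon .
\]
It satisfies $\Hess r^2\geq0$, $\Delta r^2=8$ and $|dr^2|^2\leq4r^2$. The
conformal change formula gives
$\Ric(e^{-2r^2}g_\epsilon)\geq8(1-r^2)\,g_\epsilon$. As $\epsilon\to0$, the
metric $e^{-2r^2}g_\epsilon$ converges smoothly to $e^{-2|x|^2}dx^2$ on any
fixed annulus. A cut-off on a small annulus joins the two with $\Ric>0$, and
yields $(S^2\times S^2)^\circ$.
\end{proof}

\end{document}
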